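\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\Area}{Area}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\dv}{div}
\newcommand{\CP}{\mathbb{C}P}

\begin{document}

\title[L\'evy-Gromov inequality on K\"ahler manifolds]{Optimal L\'evy-Gromov and Sobolev constants on K\"ahler manifolds with positive Ricci curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a compact K\"ahler manifold of dimension $n$, whose Ricci curvature is at least that of $\CP^n$, has isoperimetric profile at least that of the round $2n$-sphere with the same volume as $\CP^n$. This gives the optimal constant in the L\'evy-Gromov inequality for K\"ahler manifolds in every dimension. As an application we determine the optimal constant in the critical Sobolev inequality on this class of manifolds. It lies strictly between the Riemannian constant, which was the best one known, and the constant conjectured by Chakraborty, Wang and Wu.
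\end{abstract}

\maketitle

\section{Introduction}

Under a positive lower bound of the Ricci curvature, the sharp isoperimetric and Sobolev inequalities are those of the round sphere. A sphere of dimension greater than two is not K\"ahler, so one expects better constants on K\"ahler manifolds. In this paper we find the optimal ones.

We first fix the notation. Let $(M,g,J)$ be a compact connected K\"ahler manifold of complex dimension $n\geq2$ with
\begin{equation}\label{Ric}
\Ric\geq2(n+1)g.
\end{equation}
Equality holds on $\CP^n$ with the Fubini-Study metric of volume $\pi^n/n!$. Let $\mu$ be the volume measure divided by $\Vol(M)$; all $L^r$ norms are taken with respect to $\mu$. For an open set $\Omega$ with smooth boundary put $P(\Omega)=\Area(\partial\Omega)/\Vol(M)$. The isoperimetric profile of $M$ is
$$I_M(v)=\inf\{P(\Omega)\,|\,\mu(\Omega)=v\},\qquad0<v<1.$$
It is symmetric about $v=\frac12$. A geodesic ball of measure $v$ in $\CP^n$ has $P=2nv\sqrt{v^{-1/n}-1}$. Our basic estimate is a lower bound of the same form.

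\begin{theorem}\label{t1}
Let $\kappa=1+\frac{9(n-1)}{25n^2}$. If $(M,g,J)$ satisfies {\rm(\ref{Ric})}, then
\begin{equation}\label{main}
I_M(v)\geq2nw\sqrt{w^{-1/n}-\kappa},\qquad\forall\,0<w\leq v\leq\tfrac12.
\end{equation}
\end{theorem}

The L\'evy-Gromov inequality \cite{Gr} says that $I_M\geq I_{\mathbb S}$, where $\mathbb S$ is the round $2n$-sphere with the same Ricci curvature as $\CP^n$. Let $\mathbb S_*$ be the round $2n$-sphere with the same \emph{volume} as $\CP^n$. Its sectional curvature is
$$K_n=\Big(2^{2n+1}\Big/\binom{2n}{n}\Big)^{1/n},$$
and $I_{\mathbb S_*}=\theta_nI_{\mathbb S}$ with $\theta_n^2=\frac{2n-1}{2n+2}K_n$. By Bishop's theorem, $\theta_n>1$.

\begin{theorem}\label{t2}
If $(M,g,J)$ satisfies {\rm(\ref{Ric})}, then
$$I_M(v)\geq I_{\mathbb S_*}(v)=\theta_nI_{\mathbb S}(v),\qquad\forall\,0<v<1.$$
For every $n$, the constant $\theta_n$ cannot be replaced by a larger one.
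\end{theorem}

By symmetrization we obtain the sharp Sobolev inequality for this class of manifolds.

\begin{theorem}\label{t3}
If $(M,g,J)$ satisfies {\rm(\ref{Ric})}, then
\begin{equation}\label{Sob}
\|f\|_{\frac{2n}{n-1}}^2\leq\frac{1}{n(n-1)K_n}\|\nabla f\|_2^2+\|f\|_2^2,\qquad\forall f\in C^\infty(M).
\end{equation}
For every $n$, neither coefficient on the right hand side can be lowered.
\end{theorem}

\begin{remark}
Following Chakraborty, Wang and Wu \cite{CWW}, write the gradient coefficient in (\ref{Sob}) as $\frac{A}{2(n^2-1)}$. The Riemannian theorem of Ilias \cite{Il} gives $A=\frac{2n-1}{n}$, and Conjecture 1.3 of \cite{CWW} predicts $A=1$. By Theorem \ref{t3} the optimal value is $A=\frac{2(n+1)}{nK_n}$. It exceeds $1$ because $K_n^n\leq4n<(2+\frac2n)^n$, so the conjecture fails at the critical exponent in every dimension. For $n=2$ the optimal value is $\frac{3\sqrt3}{4}$.
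\end{remark}

\begin{remark}
It is suggested in \cite{BM}, on account of Obata's theorem, that the Riemannian constant cannot be improved at the critical exponent. Obata's theorem shows that the constant functions minimize the Yamabe quotient of an Einstein metric. It does not prevent them from remaining minimizers when the gradient coefficient is lowered.
\end{remark}

\begin{remark}
Letting $v\to0$ in Theorem \ref{t2} gives $\Vol(M)\leq\Vol(\CP^n)$. This is the theorem of Fujita \cite{Fuj} for K\"ahler-Einstein metrics and of K. Zhang \cite{Zh} in general. We do not use it in the proof.
\end{remark}

Let us describe the earlier work. The K\"ahler condition improves the Lichnerowicz estimate to the sharp bound $\lambda_1\geq4(n+1)$; see \cite{Fut}. Bochner formulas adapted to the complex structure were used by Munteanu \cite{Mu} for the bottom of the spectrum and by G. Liu \cite{Liu} to improve the Bishop-Gromov and Myers theorems. By B\'erard, Besson and Gallot \cite{BBG}, an improved diameter bound gives some improvement of the L\'evy-Gromov and Sobolev constants, but this does not identify the optimal ones. Baudoin and Munteanu \cite{BM} lowered the Sobolev constants at all subcritical exponents and raised the question of optimality; further results are in \cite{Ch,CWW}. At the critical exponent the Sobolev constants stated in \cite{BM,CWW} reduce to the Riemannian one, and \cite{CWW} ends by asking how to do better. The work closest in method to ours is that of Xiao and Zhou \cite{XZ}. They reprove the volume bound by applying two divergence formulas to a Green function, with coefficients depending on its logarithmic gradient. We use the same two formulas, and our model functions $a,b$ in \S2.2 agree with linear combinations of their coefficients after a change of variable and normalization. The use of an auxiliary elliptic equation in an integrated Bochner formula goes back to Reilly \cite{Re}, and our barriers play the role of the Bellman functions of Ivanisvili and Volberg \cite{IV}.

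The new point is the treatment of $\partial\Omega$. If one works on $\Omega$ and on its complement separately, the K\"ahler formulas leave boundary terms involving the Levi form, over which there is no control. We solve instead a single equation on $M$, whose right hand side jumps across $\partial\Omega$, and use the same coefficients on both sides. Then no curvature term of $\partial\Omega$ appears.

In \S2 we prove Theorem \ref{t1}, and in \S3 we deduce Theorems \ref{t2} and \ref{t3}. In \S4 we discuss what remains open. The Appendix, \S5, contains the proofs of two lemmas on explicit functions of one variable.

\section{Proof of Theorem \ref{t1}}

Throughout this section $(M,g,J)$ satisfies (\ref{Ric}), $\Omega$ is an open set with smooth boundary and $0<\mu(\Omega)<1$, and $r>2n$ is fixed. We put
$$h=\frac1n,\qquad N=\frac{n}{n-1},\qquad\sigma=\frac{1+h}{3}.$$

\subsection{Preliminary lemmas}

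We consider functions of a variable $b\geq0$, which will stand for $|\nabla f|^2$. A prime denotes $d/db$. For a function $a=a(b)$ write
$$q=\frac ab,\qquad p=a',\qquad D=(1+q)p+\frac{q}{n-1}.$$

\begin{definition}
A \emph{weight} is a $C^1$, piecewise smooth function $a$ with $a(0)=a'(0)=0<a''(0)$ and $0<q\leq p\leq1$ for $b>0$. Given a weight, a function $\Psi(b)$ is a \emph{barrier of level} $\lambda$ if $\Psi/\sqrt b$ is $C^1$, piecewise smooth and positive at $b=0$, and if for each $b>0$ the polynomial
$$H(m,k)=-(a+b)mk+\frac{ak^2}{n-1}+(n+1)b+\frac12\Psi\,(m+k)$$
satisfies $H\geq n\lambda$ on the line $m+pk=\Psi'$.
\end{definition}

On this line,
\begin{equation}\label{line}
H=bDk^2-\Big((a+b)\Psi'-\frac{1-p}{2}\Psi\Big)k+\frac12\Psi\Psi'+(n+1)b.
\end{equation}
Let $(m_*,k_*)$ be the minimum point. It is characterized by $H_k=pH_m$, where subscripts denote partial derivatives. The \emph{source} of $\Psi$ is the function
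\begin{align}
F&=\sqrt b\,(m_*+k_*)+\frac{H_m(m_*,k_*)}{\sqrt b}\nonumber\\
&=\Big(1-\frac{(p+q)(1+q)}{2D}\Big)\sqrt b\,\Psi'+\Big(1+\frac{(p+q)(1-p)}{2D}\Big)\frac{\Psi}{2\sqrt b}.\label{F}
\end{align}
The two coefficients in (\ref{F}) lie in $[0,1]$ and $[1,2]$ respectively. The function $F$ is continuous, it is smooth near $b=0$, and $F(0)=\lim_{b\to0}\Psi/\sqrt b>0$.

\begin{lemma}\label{l1}
Let $\Psi_\pm$ be barriers on $[0,\infty)$ for the same weight, with levels $\lambda_\pm$ and sources $F_\pm$, such that $|\Psi_++\Psi_-|\leq S$. Suppose $f\in W^{2,r}(M)$ solves
\begin{equation}\label{PDE}
\triangle f=F_+(|\nabla f|^2)\ \text{ in }\Omega,\qquad\triangle f=-F_-(|\nabla f|^2)\ \text{ in }M\setminus\Omega.
\end{equation}
Then $S\,P(\Omega)\geq2n\big(\lambda_+\mu(\Omega)+\lambda_-\mu(M\setminus\Omega)\big)$.
\end{lemma}

\begin{proof}
First let $f$ be any smooth function. Put $\xi=\nabla f$, $b=|\xi|^2$, $U=\nabla^2f$ and $U^\pm=\frac12(U\mp JUJ)$. The field $J\xi$ is divergence free and $\nabla_{J\xi}J\xi=JUJ\xi$. Hence the Ricci identity gives
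\begin{align*}
\dv(U\xi-\triangle f\,\xi)&=|U^-|^2+|U^+|^2-(\triangle f)^2+\Ric(\xi,\xi),\\
\dv(JUJ\xi)&=|U^-|^2-|U^+|^2+\Ric(\xi,\xi).
\end{align*}
Set $V^\pm=2U^\pm\xi-\triangle f\,\xi$. The divergence of $V^-+q(b)V^+$ is then
$$\mathcal D=2|U^-|^2+2q|U^+|^2-(1+q)(\triangle f)^2+2\Ric(\xi,\xi)+2q'\langle U\xi,V^+\rangle.$$
No third derivative occurs here. By approximation, $\int_M\mathcal D\,d\mu=0$ for all $f\in W^{2,r}$.

Now let $f$ solve (\ref{PDE}). Almost everywhere on $\{\xi=0\}$ we have $U=0$, while $F_\pm(0)\neq0$. So this set has measure zero. Elsewhere put $e=\xi/\sqrt b$, $\eta=\langle Ue,e\rangle$ and $t^\pm=2\langle U^\pm e,e\rangle$, and let $Y^\pm$ be the component of $U^\pm e$ orthogonal to $e$ and $Je$. Since $U^+$ commutes with $J$ and $U^-$ anticommutes with $J$,
$$2|U^-|^2\geq(t^-)^2+8|Y^-|^2,\qquad2|U^+|^2\geq(t^+)^2+\frac{(\triangle f-t^+)^2}{n-1}.$$
Using $bq'=p-q\in[0,1]$ and $\langle U^+e,Je\rangle=0$, we also have
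\begin{align*}
2q'\langle U\xi,V^+\rangle&=2(p-q)\big(\eta(t^+-\triangle f)+2\langle Y^++Y^-,Y^+\rangle\big)\\
&\geq2(p-q)\eta(t^+-\triangle f)-|Y^-|^2.
\end{align*}
Define $m,k$ by $\triangle f-t^-=2\sqrt b\,m$ and $\triangle f-t^+=2\sqrt b\,k$. Then $\eta=\triangle f-\sqrt b(m+k)$ and $\dv e=m+k$. Substituting, we get for any $\Psi$
\begin{equation}\label{point}
\tfrac14\mathcal D+\tfrac12\dv(\Psi e)\geq\sqrt b\,\eta\,(\Psi'-m-pk)+H(m,k).
\end{equation}
In $\Omega$ take $\Psi=\Psi_+$ and write $(m,k)=(m_*+x,k_*+y)$. The equation says that $\sqrt b\,\eta=H_m(m_*,k_*)-b(x+y)$. So the terms linear in $x,y$ cancel, and the right hand side of (\ref{point}) equals
$$H(m_*,k_*)+b\Big(x^2+(p-q)xy+\big(p+\tfrac{q}{n-1}\big)y^2\Big)\geq n\lambda_+.$$
The expression $\mathcal D$ is even in $f$. The same argument for $-f$ therefore gives $\frac14\mathcal D-\frac12\dv(\Psi_-e)\geq n\lambda_-$ in $M\setminus\Omega$. The fields $\Psi_\pm e$ belong to $W^{1,r}$. Integrating and adding,
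$$n\big(\lambda_+\mu(\Omega)+\lambda_-\mu(M\setminus\Omega)\big)\leq\frac{1}{2\Vol(M)}\int_{\partial\Omega}(\Psi_++\Psi_-)\langle e,\nu\rangle\leq\frac S2P(\Omega),$$
where $\nu$ is the outer normal of $\Omega$.
\end{proof}

Equation (\ref{PDE}) has one solvability condition. We meet it by moving the barriers in a family.

\begin{lemma}\label{l2}
Let $F^t_\pm(b)$ be continuous in $(t,b)\in[-1,1]\times[0,\infty)$, with $|F_\pm^t(b)-F_\pm^t(0)|\leq L\sqrt b$ for a constant $L$. Denote by $G^t(f)$ the corresponding right hand side of {\rm(\ref{PDE})}. Suppose that
$$\int_MG^{-1}(f)\,d\mu<0<\int_MG^1(f)\,d\mu,\qquad\forall f\in C^1(M).$$
Then {\rm(\ref{PDE})} has a solution in $W^{2,r}$ for some $t$.
\end{lemma}

\begin{proof}
Put $G^t=G^{\pm1}$ for $\pm t>1$. For $f\in C^1$ of mean zero and $t\in\mathbb R$, let $c=\int G^t(f)\,d\mu$ and
$$\mathcal T(f,t)=\big(\triangle^{-1}(G^t(f)-c),\,t-c\big).$$
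This map is continuous and compact, and its fixed points solve (\ref{PDE}). By the Leray-Schauder theorem \cite[Theorem 11.3]{GT}, it suffices to bound the solutions of $(f,t)=\theta\,\mathcal T(f,t)$ for $0<\theta\leq1$.

For such a solution $(1-\theta)t=-\theta c$, which forces $|t|<1$. Moreover $\triangle f=\langle W,\nabla f\rangle+\theta(G^t(0)-c)$ with $|W|\leq L$, and $|c|\leq{\rm const}\,(1+\|f\|_{C^1})$. Suppose $\|f\|_{C^1}\to\infty$ along a sequence. Divide by this norm and pass to a limit, weakly in $W^{2,r}$ and strongly in $C^1$. We obtain a nonconstant $f_\infty$ and a bounded field $W_\infty$ such that $\triangle f_\infty-\langle W_\infty,\nabla f_\infty\rangle$ is constant. This contradicts the strong maximum principle \cite[Theorem 9.6]{GT}.
\end{proof}

\subsection{The weight and the barrier of $\CP^n$}

We use a parameter $u\geq0$, which on $\CP^n$ is the cotangent of the distance to a point. Put
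$$s=1+u^2,\qquad\beta=1-s^{-n},\qquad b=\beta s^{n-1},$$
and define $a$ by
\begin{equation}\label{a}
(n-1)(a+b)=2ns^{n-1}-2\,\frac{s^n-1}{s-1}.
\end{equation}
As $b$ increases from $0$ to $\infty$ with $u$, we may regard all these quantities as functions of $b$. We also put
$$Q=n+(n-1)q,\qquad R=n+(n-1)p,$$
and $\epsilon_2=\frac1{28}$, $\epsilon_n=\frac{1}{12(n-1)}$ for $n\geq3$. The following lemma is proved in the Appendix. It shows in particular that $a$ is a weight.

\begin{lemma}\label{l3}
{\rm(i)} The function $q$ is increasing and concave in $b$, with $q(0)=0$ and $q'(0)=\sigma/2$. The function $p$ is increasing, $q\leq p\leq\min(1,2q)$, and $p\geq\beta/3$.

{\rm(ii)} $q\leq\frac12\sigma nu^2$ and $(n-1)(1-q)u^2\leq2$.

{\rm(iii)} $\beta Q<n$ when $\beta\leq\frac34$. The equation $Ru^2=1$ has a unique root $u_0$, and $\frac12<\beta(u_0)<\frac34$.

{\rm(iv)} $(p-q)^2\leq4(n-1)\epsilon_n(1-q)D$.
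\end{lemma}

Let $m_0=\frac1u-nu$ and $k_0=-(n-1)u$. Since (\ref{a}) reads $(Q-1)b=2ns^{n-1}-2sb/u^2$, the three expressions
\begin{equation}\label{Psi0}
\Psi_0=2u(ns^{n-1}-Qb)=b\Big(\frac2u-(Q-1)u\Big)=\frac{s^n-1}{u}+bm_0+ak_0
\end{equation}
agree. By Lemma \ref{l3}(iii), $\Psi_0>0$ when $0<\beta\leq\frac34$.

\begin{lemma}\label{l4}
$\Psi_0$ is a barrier of level $1$, and $\Psi_0'=\frac1u-Ru$. The minimum of {\rm(\ref{line})} equals $n$ and is attained at $(m_0,k_0)$.
\end{lemma}

\begin{proof}
The regularity at $b=0$ is clear from the second expression in (\ref{Psi0}). We have
$$\frac{d}{du}\frac{s^n-1}{u}=b\Big(\frac1{u^2}+Q\Big)=-b\frac{dm_0}{du}-a\frac{dk_0}{du},$$
so the third expression gives $\Psi_0'=m_0+pk_0=\frac1u-Ru$. At $(m_0,k_0)$,
$$H_m=u(ns^{n-1}-b)=us\frac{db}{ds},\qquad H_m-H_k=\frac{a+b}{u}-(b-a)u.$$
The function $s(b-a)=\frac{2}{n-1}\big(\frac{s^n-1}{s-1}-n\big)$ has $s$-derivative $(a+b)/u^2$. Hence $H_k=us\frac{da}{ds}=pH_m$, and $(m_0,k_0)$ is the minimum point. Finally,
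$$\frac Hb=\frac{(Q-1)s}{2}-(n-1)u^2+2-n+\frac1{u^2}=\frac{ns(1-\beta)}{\beta}=\frac nb.\qedhere$$
\end{proof}

\begin{lemma}\label{l5}
Let $\Psi$ be a barrier of level $\lambda\geq1$ on $[0,\bar b]$, with $\Psi,\Psi_0>0$ on $(0,\bar b]$. Then $\Psi\geq\Psi_0$, and $\big((1-t)\Psi^2+t\Psi_0^2\big)^{1/2}$ is a barrier of level $1$ for $0\leq t\leq1$. If $\Psi'(\bar b)=\Psi_0'(\bar b)=0$, then $\lambda=1$.
\end{lemma}

\begin{proof}
Put $Z=\Psi^2$ and $k=-\chi\Psi$ in (\ref{line}). The barrier condition becomes
$$\Big(\frac14+\frac{(a+b)\chi}{2}\Big)Z'+\Big(bD\chi^2-\frac{(1-p)\chi}{2}\Big)Z+(n+1)b\geq n\lambda,\qquad\forall\chi\in\mathbb R.$$
It is affine in $Z$, which gives the second assertion. The function $\chi=-k_0/\Psi_0$ is positive and continuous on $[0,\bar b]$, and for this choice $Z_0=\Psi_0^2$ gives equality with level $1$. Thus $(Z-Z_0)'\geq\alpha\,(Z-Z_0)$ with $\alpha$ continuous. Since $Z-Z_0$ vanishes at $0$, we get $Z\geq Z_0$. In the last case, the minimum of (\ref{line}) at $\bar b$ is $(n+1)b-\frac{(1-p)^2Z}{16bD}$. This is at most the corresponding value for $Z_0$, namely $n$.
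\end{proof}

\subsection{Proof of Theorem \ref{t1}}

We shall use $\Psi_0$ on one side of $\partial\Omega$. The main step is to find barriers for the other side, with the same weight.

\begin{claim}\label{c0}
There is a continuous path of data $(\bar u,\Psi_+,\lambda,S)$, with $\bar u\geq u_0$ and $\lambda\geq1$, which starts with $\bar u=u_0$, $\Psi_+=\Psi_0$, and along which $\bar u\to\infty$, such that $\Psi_+$ is a barrier of level $\lambda$ on $[0,\bar b]$, $\bar b=b(\bar u)$, and
\begin{gather}
0\leq\Psi_++\Psi_0\leq S\ \text{ on }[0,\bar b],\qquad(\Psi_++\Psi_0)'(\bar b)=0,\label{C1}\\
S\tau-\lambda+1\leq(\kappa+\tau^2)^n,\qquad\forall\tau\in\mathbb R.\label{C2}
\end{gather}
\end{claim}

A bar will denote the value at $\bar u$. Call a pair $(\bar u,\epsilon)$ with $\bar u\geq u_0$ \emph{admissible} if
$$\bar\beta<\tfrac34,\ \epsilon=0;\qquad\text{or}\quad\bar\beta=\tfrac34,\ 0\leq\epsilon\leq\epsilon_n;\qquad\text{or}\quad\bar\beta>\tfrac34,\ \epsilon=\epsilon_n.$$
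These pairs form a continuous curve. Put
$$Q_\epsilon=Q+\epsilon(1-q),\qquad R_\epsilon=R+\epsilon(1-p),\qquad C=\frac{(1+q)^2}{4(n+1)Du^2}.$$
For an admissible pair, define the constants $\gamma$, $\bar T>0$ and $\lambda$ by
\begin{equation}\label{par}
\frac1\gamma=1+\bar C+\frac{2\epsilon}{n+1},\qquad\bar R_\epsilon\bar T-\frac{\gamma}{\bar T}=\bar R\bar u-\frac1{\bar u},\qquad\lambda=\bar b(\bar Q_\epsilon\bar T^2+\gamma).
\end{equation}
Since $\gamma<1$, we have $\bar T<\bar u$. Set
\begin{equation}\label{Psi+}
\Psi_+=2\sqrt{bQ_\epsilon(\lambda-\gamma b)}\ \text{ on }[0,\bar b],\qquad S=(\Psi_++\Psi_0)(\bar b).
\end{equation}
The error of this construction is measured by
$$X=\bar\beta\big(1-\gamma+\epsilon(1-\bar q)\bar u^2\big).$$
The following bound is also proved in the Appendix.

\begin{lemma}\label{l6}
For an admissible pair, $X\leq\frac9{25}(1-h)$. If $\bar\beta\geq\frac34$, then $X\leq\frac13(1-h)$.
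\end{lemma}

\begin{claim}\label{c1}
For an admissible pair, $\Psi_+$ is a barrier of level $\lambda$ and {\rm(\ref{C1})} holds. Moreover $(\Psi_++\Psi_0)'>0$ on $(0,\bar b)$.
\end{claim}

\begin{proof}
Define $T=T(b)>0$ by $\lambda=b(Q_\epsilon T^2+\gamma)$. It decreases to $\bar T$ on $(0,\bar b]$, and
$$\Psi_+=2bQ_\epsilon T,\qquad\Psi_+'=R_\epsilon T-\gamma/T.$$
For $b<\bar b$ we have $T>\bar T$, $u<\bar u$ and $p\leq\bar p$. Hence by (\ref{par}),
$$(\Psi_++\Psi_0)'>R(\bar T-\bar u)+\epsilon(1-\bar p)\bar T-\frac\gamma{\bar T}+\frac1{\bar u}=(\bar R-R)(\bar u-\bar T)\geq0.$$
The derivative vanishes at $\bar b$, so (\ref{C1}) follows.

The point $m=(n+\epsilon)T-\gamma/T$, $k=(n-1-\epsilon)T$ lies on the line $m+pk=\Psi_+'$. Expanding at this point gives
\begin{align*}
(H-n\lambda)/b&=n+1-(n+1+2\epsilon)\gamma+\epsilon\big(n(1-q)+\epsilon(1+Nq)\big)T^2,\\
(H_k-pH_m)/b&=(1+q)\gamma/T-BT,
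\end{align*}
where $B=p-q+2\epsilon(p+Nq)$. The minimum on the line is $H_{\min}=H-(H_k-pH_m)^2/(4bD)$. From
$$q(1+Nq)\leq D\leq(1+q)(p+Nq),\qquad p+Nq=D+q(1-p),$$
we get $\frac{p+Nq}{D}\leq1+\frac{1-p}{1+Nq}$ and $\frac{(1+q)B}{2D}\geq\frac{p-q}{2D}+\epsilon$. Using also $p-q+\epsilon\leq1$,
\begin{align*}
\frac{B^2}{4D}&\leq\frac{(p-q)^2}{4D}+\epsilon(p-q)(2-p)+\epsilon^2(2+Nq-p)\\
&\leq\frac{(p-q)^2}{4D}+\epsilon(1-q)+\epsilon^2(1+Nq).
\end{align*}
Therefore $(H_{\min}-n\lambda)/b\geq E_1+E_2$, where
\begin{align*}
E_1&=n+1-(n+1+\epsilon)\gamma-\frac{(1+q)^2\gamma^2}{4DT^2},\\
E_2&=\Big((n-1)\epsilon(1-q)-\frac{(p-q)^2}{4D}\Big)T^2+\frac{\gamma(p-q)}{2D}.
\end{align*}
We show that both terms are nonnegative.

By concavity, $q/b$ and $p/b=q/b+q'$ are decreasing. So
$$\frac{DT^2}{(1+q)^2}=\Big(\frac pb+\frac{q}{(n-1)(1+q)b}\Big)\frac{\lambda-\gamma b}{(1+q)Q_\epsilon}$$
is decreasing, and it suffices to check $E_1\geq0$ at $\bar b$. Since $\bar R\bar u^2\geq1$ and $\bar T<\bar u$, (\ref{par}) gives $\gamma/\bar T^2\leq\bar u^{-2}+\epsilon(1-\bar p)$. If $\epsilon>0$, then $\bar p\geq\frac14$, and so
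$$\frac{(1+\bar q)^2(1-\bar p)}{4\bar D}\leq\frac{1-\bar p^2}{4\bar p}\leq1.$$
In all cases $E_1\geq n+1-\gamma\big(n+1+2\epsilon+(n+1)\bar C\big)=0$.

If $\bar\beta>\frac34$, then $E_2\geq0$ by Lemma \ref{l3}(iv). Suppose $\bar\beta\leq\frac34$. Then $\bar s^n\leq4$ and $\bar\beta\bar Q_\epsilon\leq n+\epsilon$, so
$$\lambda\leq\frac4{\bar s}\big((n+\epsilon)\bar u^2+\bar\beta\big)\leq4\Big(\log4+\frac34\Big)<9.$$
By Lemma \ref{l6}, $\gamma\geq1-2X\geq0.28+0.72h$. Consequently
$$(p-q)T^2=\frac{q'(\lambda-\gamma b)}{Q_\epsilon}\leq\frac{\sigma\lambda}{2n}\leq\frac32h(1+h)\leq2\gamma,$$
which again gives $E_2\geq0$.
\end{proof}

\begin{claim}\label{c2}
For an admissible pair, {\rm(\ref{C2})} holds.
\end{claim}

\begin{proof}
All quantities are evaluated at $\bar u$, and we drop the bars. Put $d=u-T>0$ and $\delta=Qu-Q_\epsilon T=Qd-\epsilon(1-q)T$. By (\ref{Psi0}) and (\ref{par}),
$$S\tau-\lambda+1=s^n+s^{n-1}\big(2nu(\tau-u)+X-\beta Q_\epsilon d^2-2\beta\delta(\tau-u)\big).$$
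The tangent line of $x\mapsto x^n$ at $s$ gives
$$(\kappa+\tau^2)^n\geq s^n+s^{n-1}\big(2nu(\tau-u)+n(\kappa-1)+n(\tau-u)^2\big).$$
After minimizing the difference in $\tau$, it remains to prove
$$E:=X-\beta Q_\epsilon d^2+\frac{\beta^2\delta^2}{n}\leq n(\kappa-1)=\frac9{25}(1-h).$$
Since $\delta^2\leq Q^2d^2+\epsilon^2(1-q)^2u^2$, Lemma \ref{l3}(ii) shows that
$$E\leq X+\beta Qd^2\Big(\frac{\beta Q}{n}-1\Big)+\epsilon^2.$$
If $\beta<\frac34$, then $E\leq X$ and Lemma \ref{l6} applies. Suppose $\beta\geq\frac34$. By (\ref{par}),
$$Rd=\epsilon(1-p)T-\frac\gamma T+\frac1u\leq\frac{X}{\beta u}.$$
Also $\beta Q/n-1\leq\beta(1-h)q$ and $n\leq Q\leq R$. So the middle term is at most $(1-h)qX^2/(nu^2)\leq X^2/6$. Lemma \ref{l6} now gives
$$E\leq\frac{19}{54}(1-h)+\frac1{576}<\frac9{25}(1-h).\qedhere$$
\end{proof}

\begin{proof}[Proof of Claim \ref{c0}]
For the admissible pair $(u_0,0)$ we have $\Psi_+'(\bar b)=\Psi_0'(\bar b)=0$, so $\lambda\leq1$ by Lemma \ref{l5}. If $\bar\beta\geq\frac34$, then $\bar R_\epsilon\bar T^2\geq\gamma$ and $\bar R_\epsilon\leq2\bar Q_\epsilon$ give
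$$\lambda\geq\tfrac32\gamma\bar b\geq\tfrac32(\bar\beta-X)\bar s^{n-1}\geq\tfrac32\cdot\tfrac5{12}\cdot2>1.$$
Hence there is a last admissible pair $(u_1,0)$ with $\lambda=1$, and $\beta(u_1)<\frac34$. From this pair on we use the data (\ref{par}), (\ref{Psi+}), to which Claims \ref{c1} and \ref{c2} apply.

Let $\Psi_1,S_1$ be the data at $(u_1,0)$. It remains to join $\Psi_0$ to $\Psi_1$. For $\bar u\in[u_0,u_1]$ take
$$\Psi_+=\sqrt{Z_t},\qquad Z_t=(1-t)\Psi_1^2+t\Psi_0^2,\qquad\lambda=1,\qquad S=S_1.$$
By Lemma \ref{l5} this is a barrier and $\Psi_0\leq\Psi_+\leq\Psi_1$. So we only have to choose $t\in[0,1]$ such that
$$\phi(t):=\big(Z_t'+2\Psi_0'\sqrt{Z_t}\big)(\bar b)=0.$$
If $u_0=u_1$, every $t$ works and we let $t$ run from $1$ to $0$. Suppose $u_0<u_1$. The function $\phi$ is convex because $\Psi_0'(\bar b)\leq0$. We have $\phi(0)\geq0$, with equality only for $\bar u=u_1$. We have $\phi(1)\leq0$, with equality only for $\bar u=u_0$, in which case $\phi$ is affine. Thus $\phi$ has a unique zero in $[0,1]$. It depends continuously on $\bar u$ and runs from $1$ to $0$.
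\end{proof}

\begin{proof}[Proof of Theorem \ref{t1}]
For each point of the path in Claim \ref{c0}, extend $a$, $\Psi_+$ and $\Psi_-:=\Psi_0|_{[0,\bar b]}$ to $b\geq\bar b$ by their tangent lines. Then $a$ is still a weight, and $0\leq\Psi_++\Psi_-\leq S$ on $[0,\infty)$.

We check that $\Psi_\pm$ are still barriers. For $b\geq\bar b$ we have $p=\bar p$ and $\Psi_\pm'=\pm\rho$, where $\rho=\bar R\bar u-1/\bar u\geq0$. At a fixed point of the line $m+pk=\pm\rho$,
\begin{align*}
\frac{dH}{db}&=p(N+p)k^2\mp\frac{1+3p}{2}\rho k+\frac{\rho^2}{2}+n+1\\
&\geq n+1-\frac{\rho^2(1-p)^2}{16p(N+p)}.
\end{align*}
Now $\rho\leq(n-1)(N+p)\bar u$, $(n-1)(1-p)\bar u^2\leq2$ and $(n-1)(N+p)(1-p)\leq n$. So the subtracted term is at most $n/(8p)$, which is less than $n$ as $p\geq\frac16$. Thus $H$ increases for $b\geq\bar b$, and $\Psi_+,\Psi_-$ are barriers of levels $\lambda$ and $1$ on $[0,\infty)$.

By (\ref{F}), the sources $F_\pm$ satisfy the continuity and growth conditions of Lemma \ref{l2} on every compact piece of the path. At the starting point $F_+=F_-$. Consider now $\bar u\to\infty$. Both $\Psi_0$ and $\Psi_0'$ are negative for large $b$, so (\ref{F}) shows that $\sup F_-$ stays bounded above. On the other hand $\bar T$ and $\rho$ tend to infinity. Hence eventually $\Psi_+'>0$ everywhere, and
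$$F_+\geq\frac{\Psi_+}{2\sqrt b}\geq\frac12\min(\bar T,\rho)\sqrt{\bar b}\to\infty.$$
We stop the path at a point where $v\inf F_+>\sup F_-$, with $v=\min(\mu(\Omega),1-\mu(\Omega))$, and parametrize this piece by $t\in[0,1]$. For $t\in[-1,0]$ we use the data at $-t$ with $\Psi_+$ and $\Psi_-$ interchanged. This family satisfies all the hypotheses of Lemma \ref{l2}, so (\ref{PDE}) is solvable for some $t$.

Since $\lambda\geq1$, Lemma \ref{l1} gives, for either sign of $t$ and any $0<w\leq v$,
$$S\,P(\Omega)\geq2n(\lambda w+1-w).$$
Note that $\kappa^n<2$, and take $\tau=\sqrt{w^{-1/n}-\kappa}$ in (\ref{C2}). It gives $\lambda w+1-w\geq Sw\tau$. Therefore $P(\Omega)\geq2nw\tau$, which is (\ref{main}).
\end{proof}

\section{Proof of Theorems \ref{t2} and \ref{t3}}

In this section we write $\ell=2n-1$.

\begin{lemma}\label{l7}
$\kappa\leq\kappa_*:=\ell\,(2n)^{-2n/\ell}K_n$.
\end{lemma}

\begin{proof}
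For $n=2,3,4,5$, the values of $\kappa$ are $1.09$, $1.08$, $1.0675$, $1.0576$, and those of $K_n^n$ are $\frac{16}{3}$, $\frac{32}{5}$, $\frac{256}{35}$, $\frac{512}{63}$. The corresponding values of $\kappa_*$ exceed $1.091$, $1.081$, $1.069$, $1.059$.

Let $n\geq6$. Wallis' inequality $4^n/\binom{2n}{n}\geq\sqrt{\pi(n+\frac14)}$ gives $K_n^{2n}\geq\pi(4n+1)$. Together with $\ell\log(1-\frac1{2n})\geq-1+\frac1{4n}$ and $\log2\pi>1.837$, this yields
$$n\ell\log\kappa_*\geq0.837n+\frac12-\frac1{32n}-\frac12\log\big(\pi(4n+1)\big).$$
On the other hand $n\ell\log\kappa\leq0.72n-1.08+0.36/n$. The difference is at least $0.117n+1.51-\frac12\log(\pi(4n+1))$, which is positive at $n=6$ and increasing.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t2}]
For a positive function $I(w)$ put
$$Y[I]=\Big(\frac{I}{2n}\Big)^{-2/\ell}-\Big(\frac1\ell\frac{dI}{dw}\Big)^2.$$
The unit $(2n-1)$-sphere has area $2n\Vol(\mathbb S_*)$. So a ball of radius $\varrho$ in $\mathbb S_*$ has $P=2n\big(\sin(\sqrt{K_n}\varrho)/\sqrt{K_n}\big)^\ell$, and it follows that $Y[I_{\mathbb S_*}]=K_n$.

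Let $\mathcal I(w)=2nw\tau$ with $\tau=\sqrt{w^{-1/n}-\kappa}$. Then $d\mathcal I/dw=\ell\tau-\kappa/\tau$. Write $\tau^2=\kappa t/\ell$. The function $\mathcal I$ increases on the interval $(0,w_1]$ corresponding to $t\geq1$. There
$$\frac\ell\kappa Y[\mathcal I]=(\ell+t)^{1+1/\ell}t^{-1/\ell}-\frac{(t-1)^2}{t}.$$
The $t$-derivative of the right hand side is
$$\Big(1-\frac1t\Big)\Big(\big(1+\tfrac\ell t\big)^{1/\ell}-1-\frac1t\Big)\leq0.$$
Hence $Y[\mathcal I]$ is at most its value at $t=1$, which is $\kappa K_n/\kappa_*\leq K_n$. In particular $\mathcal I(w_1)\geq2nK_n^{-\ell/2}=\max I_{\mathbb S_*}$.

Let $v\leq\frac12$ and $I_1=\mathcal I(\min(v,w_1))$. By Theorem \ref{t1}, $I_M(v)\geq I_1$. If $I_1\geq\max I_{\mathbb S_*}$ we are done. Otherwise $v<w_1$, and $Y[\mathcal I]\leq K_n$ gives
$$v\leq\int_0^{I_1}\frac{dI}{\ell\sqrt{(I/2n)^{-2/\ell}-K_n}}.$$
The right hand side is the point of $(0,\frac12)$ at which $I_{\mathbb S_*}$ equals $I_1$. So $I_{\mathbb S_*}(v)\leq I_1$. The case $v>\frac12$ follows by symmetry.

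As $v\to0$, the perimeters of the balls of measure $v$ in $\CP^n$ and in $\mathbb S_*$ are both asymptotic to $2nv^{1-1/(2n)}$. Thus $\theta_n$ is optimal.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t3}]
We use symmetrization as in \cite{Il,BBG}. By approximation we may assume that $f$ is a positive Morse function. Let $f_*$ be the radially decreasing function on $\mathbb S_*$ which has the same distribution with respect to the normalized measure. Put $v(t)=\mu(f>t)$. By the coarea formula, the Schwarz inequality and Theorem \ref{t2},
$$\|\nabla f\|_2^2\geq\int\frac{I_M(v(t))^2}{-v'(t)}\,dt\geq\int\frac{I_{\mathbb S_*}(v(t))^2}{-v'(t)}\,dt=\|\nabla f_*\|_2^2.$$
Aubin's sharp Sobolev inequality on the $2n$-sphere of curvature $K_n$ is exactly (\ref{Sob}) for $f_*$; see \cite{Au,He}. This proves (\ref{Sob}) for $f$.

Constant functions show that the second coefficient is optimal. On any closed manifold of real dimension $2n$, functions concentrating at a point show that the first coefficient must be at least
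$$\frac1{n(n-1)}\Big(\frac{\Vol(M)}{\Vol(S^{2n}(1))}\Big)^{1/n};$$
see \cite{Au,He}. For $M=\CP^n$ this number is $\frac1{n(n-1)K_n}$.
\end{proof}

\section{Further remarks and questions}

\begin{remark}
One cannot take $\kappa=1$ in Theorem \ref{t1}; that is, the balls of $\CP^n$ are not a lower bound at all volumes. In the Einstein product $\CP^1\times\CP^{n-1}$, the product of a hemisphere with $\CP^{n-1}$ has $v=\frac12$ and $P^2=\frac{n+1}{2}$. So any constant for which (\ref{main}) holds is at least
$$2^{1/n}-\frac{n+1}{2n^2}\geq1+\frac{n-1}{8n^2}.$$
Thus our $\kappa-1$ has the right order in $n$. We do not claim that the number $\frac9{25}$ is optimal.
\end{remark}

Theorem \ref{t2} gives the best multiple of the spherical profile. It does not give the infimum of $I_M(v)$ for each fixed $v$. A formal computation with circle invariant metrics suggests the following, which we have not proved.

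\begin{question}
Does {\rm(\ref{Ric})} imply
$$I_M(v)^2\geq4(n+1)\min_\varphi\int_0^1\big(\min(v,t)-vt\big)\varphi(t)^{\frac1n-1}\,dt,$$
where $\varphi$ runs over the nonnegative affine functions on $[0,1]$ with $\varphi(v)=1$? The choice $\varphi=t/v$ gives the balls of $\CP^n$.
\end{question}

\begin{question}
What are the optimal constants under {\rm(\ref{Ric})} in the subcritical and logarithmic Sobolev inequalities? Are they those of $\CP^n$?
\end{question}

\section{Appendix. Estimates on the model weight}

We use the variable $y=\frac n2\log s$, so that $\beta=1-e^{-2y}$ and $b=e^{2(1-h)y}-e^{-2hy}$. Let $\mathcal L(y)=\coth y-\frac1y$. From (\ref{a}) and its derivative we obtain
\begin{gather}
(n-1)(1+q)=\frac{2n}{\beta}-\frac{2s}{u^2},\qquad(n-1)q=n\mathcal L(y)-\mathcal L(y/n),\label{A1}\\
\beta(1+q)=\frac2{n-1}\sum_{j=1}^{n-1}(1-s^{-j}),\label{A2}\\
(n-\beta)p=\beta+\frac2{n-1}\sum_{j=1}^{n-1}(n-1-j)(1-s^{-j}).\label{A3}
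\end{gather}

\begin{proof}[Proof of Lemma \ref{l3}]
(i) By (\ref{A1}), $q$ vanishes at $y=0$ with $q_y=\sigma$ there, and $q\to1$ as $y\to\infty$. Moreover
$$(n-1)q_{yy}=\frac{2n}{y^3}\big(\psi(y)-\psi(y/n)\big),\qquad\psi(y)=\frac{y^3\cosh y}{\sinh^3y}.$$
The function $\psi$ is decreasing: this amounts to $2y(2+\cosh2y)\geq3\sinh2y$, which follows from the power series. So $q$ is concave and increasing in $y$. Since $b$ is convex and increasing in $y$, with slope $2$ at $0$, the assertions on $q$ follow. In particular $0\leq p-q=bq'\leq q$.

For $j<n$, the ratio $(1-s^{-j})/\beta$ increases with $s$, starting from $j/n$. So by (\ref{A3}), $p/\beta$ increases, starting from $\sigma$. The same formula shows that $p\leq1$.

(ii) We have $q\leq\sigma y\leq\frac12\sigma nu^2$. The second inequality follows from (\ref{A1}) and $\beta\leq1$.

(iii) If $\beta\leq\frac34$, then $y\leq\log2$ and $Q/n\leq1+\frac13\log2<\frac43$. The function $Ru^2$ is increasing. At $\beta=\frac34$ it exceeds $\log4>1$. At $\beta=\frac12$, by $p\leq2\sigma y$, it is at most
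$$\Big(1+\frac{(1-h^2)\log2}{3}\Big)n(2^{1/n}-1).$$
This is less than $1.174\cdot0.829<1$ for $n=2$, and less than $1.232\cdot0.78<1$ for $n\geq3$.

(iv) We have $p-q\leq p(1-q)$, $p-q\leq\min(q,1-q)$ and $D\geq(1+q)p$. Hence
$$\frac{(p-q)^2}{4D(1-q)}\leq\frac{p-q}{4(1+q)}\leq\frac1{12},$$
which settles the case $n\geq3$. For $n=2$ we have $q=\frac{s-1}{s+1}$ and $p=\frac{2q}{1+q^2}$. The left hand side is then
$$\frac{q(1-q)}{4(1+q^2)}\cdot\frac{(1+q)^2}{2+(1+q)^2}\leq\frac{\sqrt2-1}{8}\cdot\frac23<\frac1{28}.\qedhere$$
\end{proof}

\begin{proof}[Proof of Lemma \ref{l6}]
We drop the bars; note that $\beta>\frac12$. By (\ref{par}),
\begin{equation}\label{A4}
X\leq\frac1\Xi+\frac{2\epsilon}{n+1}+\epsilon\beta(1-q)u^2,\qquad\Xi=\frac{1+C}{\beta C}=\frac1\beta+\mathcal A\beta+\mathcal B,
\end{equation}
where
$$\mathcal A=4(n+1)\frac{u^2}{\beta(1+q)}\cdot\frac p\beta,\qquad\mathcal B=\frac{4(n+1)}{n-1}\cdot\frac{u^2}{\beta}\cdot\frac{q}{(1+q)^2}.$$
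Each function $(1-s^{-j})/u^2=s^{-1}+\dots+s^{-j}$ is decreasing. So by (\ref{A2}) and the preceding proof, $\mathcal A$ and $\mathcal B$ increase with $u$. We estimate them at $\beta=\frac12$ and $\beta=\frac34$.

The partial fraction expansion of $\coth$ gives $\frac13-\frac{y^2}{15}\leq\frac{d\mathcal L}{dy}\leq\frac13$. By (\ref{A1}), $q_y\geq\sigma(1-\frac{y^2}{4})$ for $n\geq3$. The same bound holds for $n=2$, where $q=\tanh\frac y2$. Since $p=q+\frac{\beta q_y}{2(1-h\beta)}$, we get for $y\leq1$
\begin{gather*}
\sigma y\Big(1-\frac{y^2}{12}\Big)\leq q\leq\sigma y,\qquad nu^2\geq2y(1+hy),\\
p\geq q+\frac{\sigma\beta}{2}(1+h\beta)\Big(1-\frac{y^2}{4}\Big).
\end{gather*}
Inserting $y=\frac12\log2$ and $y=\log2$ gives the first four rows below, and these imply the last two.
$$\begin{array}{r|l|l}
&\beta=1/2&\beta=3/4\\ \hline
q\geq&0.3431\,\sigma&0.665\,\sigma\\
p\geq&0.5855\,\sigma(1+0.2h)&0.994\,\sigma(1+0.2h)\\
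1+q\leq&1.1156\,(1+0.11h)&1.232\,(1+0.2h)\\
nu^2\geq&0.6931\,(1+0.34h)&1.386\,(1+0.69h)\\ \hline
\mathcal A\geq&1.94\,(1+h)^2(1+0.34h)&2.65\,(1+h)^2(1+0.69h)\\
\mathcal B\geq&0.5\,h(1+h)^2/(1-h)&1.07\,h(1+h)^2/(1-h)
\end{array}$$

For $\beta\geq\frac12$ we use $\Xi\geq2\sqrt{\mathcal A}+\mathcal B$ and the first column. As $h\leq\frac12$,
\begin{align*}
(1-h)\Xi&\geq2.78(1-h^2)(1+0.16h)+0.5h(1+h)^2\\
&=2.78+0.9448h-1.78h^2+0.0552h^3\geq2.78>\tfrac{25}{9}.
\end{align*}
This proves the lemma when $\beta<\frac34$, since then $\epsilon=0$.

Let $\beta\geq\frac34$ and $n\geq3$. For a constant $c\geq\frac{16}9$, the function $1/\beta+c\beta$ increases on $[\frac34,1]$. So the second column gives
$$\Xi\geq\tfrac43+(1+h)^2(1.98+2.4h+h^2)\geq3.3+6.3h+7.7h^2+4h^3.$$
The product of the last polynomial with $1-h-\frac{27}{16}h^2$ is concave on $[0,\frac13]$ and exceeds $3$ at both ends. Hence $1/\Xi\leq\frac13(1-h)-\frac9{16}h^2$. By Lemma \ref{l3}(ii), the other two terms in (\ref{A4}) add up to at most
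$$\frac{2\epsilon_n}{n+1}+\frac{2\epsilon_n}{n-1}=\frac{h^2}{3(1-h)(1-h^2)}\leq\frac9{16}h^2.$$
Thus $X\leq\frac13(1-h)$.

Finally let $\beta\geq\frac34$ and $n=2$, so that $u\geq1$. Here
$$\frac{D}{(1+q)^2}=\beta\Big(\frac{s(s+1)}{2(s^2+1)}+\frac14\Big)\geq\frac34\beta,\qquad\beta(1-q)u^2=2\Big(1-\frac1s\Big)^2.$$
Since $1/\Xi\leq\beta C\leq1/(9u^2)$, (\ref{A4}) gives
$$X\leq\frac1{9u^2}+\frac1{14}\Big(1-\frac1s\Big)^2+\frac1{42}.$$
The first two terms add up to at most $\frac19+\frac2{63}=\frac17$ if $u^2\leq2$, and to at most $\frac1{18}+\frac1{14}<\frac17$ if $u^2\geq2$. Hence $X\leq\frac16=\frac13(1-h)$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Au} T. Aubin, \emph{Some nonlinear problems in Riemannian geometry}, Springer, 1998.

\bibitem{BM} F. Baudoin and O. Munteanu, \emph{Improved Beckner-Sobolev inequalities on K\"ahler manifolds}, J. Geom. Anal. 31 (2021); arXiv:1905.06781.

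\bibitem{BBG} P. B\'erard, G. Besson and S. Gallot, \emph{Sur une in\'egalit\'e isop\'erim\'etrique qui g\'en\'eralise celle de Paul L\'evy-Gromov}, Invent. Math. 80 (1985), 295--308.

\bibitem{Ch} S. Chakraborty, \emph{Sobolev inequalities on K\"ahler manifolds}, arXiv:2602.18337.

\bibitem{CWW} S. Chakraborty, X. Wang and T. Wu, \emph{Spectral improvements of geometric inequalities on closed K\"ahler manifolds}, arXiv:2609.03287.

\bibitem{Fuj} K. Fujita, \emph{Optimal bounds for the volumes of K\"ahler-Einstein Fano manifolds}, Amer. J. Math. 140 (2018), 391--414.

\bibitem{Fut} A. Futaki, \emph{K\"ahler-Einstein metrics and integral invariants}, Lecture Notes in Math. 1314, Springer, 1988.

\bibitem{GT} D. Gilbarg and N. Trudinger, \emph{Elliptic partial differential equations of second order}, 2nd ed., Springer, 1983.

\bibitem{Gr} M. Gromov, \emph{Paul L\'evy's isoperimetric inequality}, Appendix C in \emph{Metric structures for Riemannian and non-Riemannian spaces}, Birkh\"auser, 1999.

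\bibitem{He} E. Hebey, \emph{Nonlinear analysis on manifolds: Sobolev spaces and inequalities}, Courant Lecture Notes 5, 1999.

\bibitem{Il} S. Ilias, \emph{Constantes explicites pour les in\'egalit\'es de Sobolev sur les vari\'et\'es riemanniennes compactes}, Ann. Inst. Fourier 33 (1983), 151--165.

\bibitem{IV} P. Ivanisvili and A. Volberg, \emph{Isoperimetric functional inequalities via the maximum principle: the exterior differential systems approach}, arXiv:1511.06895.

\bibitem{Liu} G. Liu, \emph{K\"ahler manifolds with Ricci curvature lower bound}, Asian J. Math. 18 (2014); arXiv:1108.4232.

\bibitem{Mu} O. Munteanu, \emph{A sharp estimate for the bottom of the spectrum of the Laplacian on K\"ahler manifolds}, J. Differential Geom. 83 (2009), 163--187.

\bibitem{Re} R. Reilly, \emph{Applications of the Hessian operator in a Riemannian manifold}, Indiana Univ. Math. J. 26 (1977), 459--472.

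\bibitem{XZ} Y. Xiao and L. Zhou, \emph{Volume comparison and spectral pinching for K\"ahler manifolds with positive Ricci curvature}, arXiv:2612.50259.

\bibitem{Zh} K. Zhang, \emph{On the optimal volume upper bound for K\"ahler manifolds with positive Ricci curvature} (with an appendix by Y. Liu), Int. Math. Res. Not. (2022); arXiv:2001.04169.

\end{thebibliography}

\end{document}
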